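\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}\newcommand{\K}{\mathbb K}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cI}{\mathcal I}\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Stab}{Stab}\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Imm}{Im}\DeclareMathOperator{\Ree}{Re}\DeclareMathOperator{\tr}{tr}
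\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Arg}{Arg}\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Herm}{Herm}\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Hearts and Stability Manifolds of Abelian Varieties]{Hearts and Stability Manifolds of Abelian Varieties under the Fourier-Mukai Transforms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fourier-Mukai transforms, Abelian varieties, Bridgeland stability conditions, Bogomolov-Gieseker inequality}

\begin{abstract}
We describe all equivalences between hearts of Bridgeland stability conditions on complex abelian varieties of any dimension. Each of them is induced by a Fourier-Mukai transform. A Fourier-Mukai transform induces one, up to an even shift, exactly when it preserves the imaginary part of the central charge up to a positive factor. This turns a theorem of Piyaratne on abelian threefolds into a necessary and sufficient criterion. We then determine the whole stability manifold, its Fourier-Mukai symmetries and the optimal Bogomolov-Gieseker type inequalities for every abelian threefold. We do the same for abelian fourfolds whose Hodge ring is generated by divisors, with an additional hypothesis for one type of endomorphism algebra.
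\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Bridgeland stability conditions on abelian varieties}
Let $X$ be a complex abelian variety of dimension $n$, with numerical Grothendieck group $\Lambda$. We write $\Stab(X)$ for the space of stability conditions \cite{Br1} with the support property with respect to $\Lambda$. A complexified ample class $\Omega$ gives the central charge
$$Z_\Omega=-\int_Xe^{-\Omega}\ch .$$
For $n=3$, Bayer, Macr\`i and Toda \cite{BMT} proposed a double tilt $\cA_\Omega$ of the category of coherent sheaves as its heart. This gives a stability condition by \cite{MP,BMS,Pi}, and it lies in $\Stab(X)$ by \cite{OPT}. In any dimension there is a unique $\sigma_\Omega=(Z_\Omega,\cP_\Omega)\in\Stab(X)$ for which skyscraper sheaves have phase one (Section \ref{sec:model}). We keep the notation $\cA_\Omega$ for its heart.

\subsection{Hearts under Fourier-Mukai transforms}
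Let $\Phi_\cE:D^b(X)\to D^b(Y)$ be a Fourier-Mukai (FM) transform whose kernel is a vector bundle of rank $r$, with slopes $D_X$ and $D_Y$ along the two factors. By \cite[Theorem 3.3]{Pi} and Zariski density, there is a rational map $u\mapsto u^\vee$ from $\NS_\C(X)$ to $\NS_\C(Y)$ such that
\begin{equation}\label{eq:FM}
\Phi_\cE(e^{-D_X+u})=r\,\frac{u^n}{n!}\,e^{D_Y-u^\vee}.
\end{equation}
The main theorem of Piyaratne \cite[Theorems 1.1 and 1.3]{Pi} concerns $n=3$ and $u=\lambda e^{i\pi/3}\ell$, with $\lambda>0$ and $\ell$ ample. It states that $\Phi_\cE[1]$ carries $\cA_{-D_X+u}$ onto $\cA_{D_Y-u^\vee}$. Our first result treats all stability conditions in all dimensions, and includes the converse.

\begin{thm}\label{thm:hearts}
Let $(Z,\cA)\in\Stab(X)$ and $(Z',\cA')\in\Stab(Y)$, where $X$ and $Y$ are complex abelian varieties.
\begin{enumerate}
\item Every $\C$-linear equivalence of abelian categories $\cA\to\cA'$ is isomorphic to the restriction of an FM transform.
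\item An FM transform $\Phi:D^b(X)\to D^b(Y)$ satisfies $\Phi[2k](\cA)=\cA'$ for some $k\in\Z$ if and only if $\Imm Z'\circ\Phi$ is a positive multiple of $\Imm Z$.
\end{enumerate}
\end{thm}

For a complexified ample class $u$, let $\Arg u\in(0,n\pi)$ be the continuous argument of $u^n$ that equals $n\pi/2$ on purely imaginary classes.

\begin{cor}\label{cor:FM}
Let $n\ge3$, let $\Omega,\Omega'$ be complexified ample classes on $X,Y$, and put $u=\Omega+D_X$. Then
$$\Phi_\cE[k](\cA_\Omega)=\cA_{\Omega'}\iff \Omega'=D_Y-u^\vee\ \text{ and }\ \Arg u=k\pi .$$
\end{cor}

\subsection{Stability manifolds of threefolds and fourfolds}
Let $U(X)$ be the set of $Z\in\Hom(\Lambda,\C)$ with no zero on the closure of
$$\{[e^{B-i\omega}]: B,\omega\in\NS_\R(X),\ \omega\text{ ample}\}\subset\mathbb P(\Lambda_\C).$$
For fourfolds we consider the following condition.
\begin{itemize}
\item[$(*)$] The Hodge ring of $X$ is generated by divisors. If every simple factor of $\End(X)_\R$ is $M_2(\R)$ or $M_2(\C)$, then $X$ is isogenous to a product of elliptic curves or has a supersingular specialization.
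\end{itemize}

\begin{thm}\label{thm:stab}
Let $X$ be any abelian threefold, or an abelian fourfold satisfying $(*)$. The central charge identifies $\Stab(X)$ with the universal cover of $U(X)$, and $\Phi_\cE$ acts on it by formula \eqref{eq:action}. If $X$ is a threefold, the heart of every stability condition equals $\cP_\Omega(\psi,\psi+1]$ for a unique pair $(\Omega,\psi)$.
\end{thm}

\begin{thm}\label{thm:BG}
Let $X$ be as in Theorem \ref{thm:stab}, and let $\Gamma\subset\Lambda_\R$ be the closure of $\{se^x:s\in\R,\ x\in\NS_\R(X)\}$. If $F$ is semistable of phase $\phi$ for $(Z,\cP)\in\Stab(X)$, then $\ch(F)$ lies in the convex cone generated by
$$\{v\in\Gamma: Z(v)\in\R_{>0}e^{i\pi\phi}\}.$$
\end{thm}

Every such generator is a limit of positive multiples of classes of shifted semihomogeneous bundles, which are semistable with phases tending to $\phi$. In this sense the Bogomolov-Gieseker type inequalities in Theorem \ref{thm:BG} are optimal.

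\subsection{Main ingredients}
Twists by rational classes act continuously on $\Stab(X)$, and ample twists increase phases. Twisting on both $X$ and its dual increases phases at a uniformly positive rate (Proposition \ref{prop:speed}). This leads to Theorem \ref{thm:hearts}. It also reduces the construction of stability conditions to a question about their imaginary parts (Proposition \ref{prop:pencil}). We answer that question with a normal form under the real group of FM symmetries (Proposition \ref{prop:normal}). For fourfolds we need further inequalities, which come from divisor classes that appear after reduction modulo a prime.

\subsection{Higher dimensional abelian varieties}
We do not determine $\Stab(X)$ for $n\ge5$, or for fourfolds that fail $(*)$. Corollary \ref{cor:FM} gives the equivalences predicted in \cite[Conjecture 1.5]{Pi} for the hearts of the $\sigma_\Omega$. For $n\ge4$ we make no claim that these hearts are the iterated tilts proposed in \cite[Conjecture 4.3]{Pi}.

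\subsection{Relation to the existing works}
Equivalences of hearts on surfaces were studied by Huybrechts \cite{Hu} and Yoshioka \cite{Yo}. Theorem \ref{thm:stab} was proved for threefolds of Picard rank one in \cite{BMS,FLZ}. For powers of an elliptic curve $E$ without complex multiplication, the description by $U(X)$ is a conjecture of Kontsevich; see \cite{Ha}. The closest earlier result is due to Haiden and Sung \cite{HS}, who proved it for a component of $\Stab(E^3)$. They also suggested that all hearts on $E^3$ agree up to symmetry.

Twists of stability conditions by semihomogeneous bundles come from Polishchuk \cite{Po2}. The emphasis on imaginary parts, the Bayer property and restriction to subvarieties come from Li \cite{Li1,Li2}. Lemma \ref{lem:compare} adapts the uniqueness argument of Li, Macr\`i, Perry, Stellari and Zhao for products of curves \cite{LMPSZ}. Proposition \ref{prop:lift} uses Langton's algorithm as in \cite{BLM}; deformation results of this kind are announced in \cite{LMPSZ}.

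\subsection{Notation}
\begin{itemize}
\item $S=S(X)\subset\Hom(\Lambda,\C)$ is the image of $\Stab(X)$. We put $\Imm S=\{\Imm Z:Z\in S\}$, and $\cI(X)$ is its closure.
\item For $\sigma=(Z,\cP)$ we write $Z=f+ig$ and $\cA=\cP(0,1]$. The extreme Harder-Narasimhan (HN) phases are $\phi^\pm$.
\item $L$ is a symmetric very ample line bundle and $H=c_1(L)$. A divisor class also denotes the operator of multiplication by it.
\item $\Psi:D^b(X)\to D^b(\widehat X)$ is the FM transform given by the Poincar\'e bundle.
\item $\mathbb H$ denotes the quaternions.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}
In this section and the next, the ground field is any algebraically closed field.

\subsection{Deformations and masses}
We use the following facts from \cite{Br1,Br2,Ba}. The map $\Stab(X)\to\Hom(\Lambda,\C)$ is a local homeomorphism. If $\|v\|\le C|Z(v)|$ on $\sigma$-semistable classes, it has a section through $\sigma$ over a ball whose radius depends only on $C$. On this ball the slicing moves by $O(\|Z'-Z\|)$. A stable object stays stable under small deformations. The heart is constant along a path on which $\Imm Z$ is constant. The set $S$ is invariant under $\mathrm{GL}_2^+(\R)$.

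If $F$ has HN factors $F_j$ of phases $\phi_j$, put
$$m_{\sigma,t}(F)=\sum|Z(F_j)|e^{t\phi_j},\qquad m_\sigma=m_{\sigma,0}.$$
These functions are subadditive on exact triangles \cite[Proposition 3.3]{Ik}. Hence the functions $\sigma\mapsto\log m_{\sigma,t}(F)$, for $F\ne0$, are equicontinuous.

\subsection{Induced stability conditions}
We need three results of Polishchuk \cite[Section 2 and Theorem 3.5.1]{Po1}; see also \cite{Li2,LLL}.
\begin{itemize}
\item Every $\sigma\in\Stab(X)$ is invariant under translations and under $\mathrm{Pic}^0(X)$.
\item Let $\iota:Y'\to Y$ be a finite morphism of smooth projective varieties, and $(Z,\cP)$ a stability condition on $Y$. If $\iota_*\cO_{Y'}\otimes\cP(\phi)\subset\cP[\phi,\infty)$ for all $\phi$, then the categories $\{F:\iota_*F\in\cP(\phi)\}$ form a stability condition with charge $Z\circ\iota_*$.
\item An isogeny $\pi:X'\to X$ gives a bijection $\Stab(X)\to\Stab(X')$, under which $\pi^*$ and $\pi_*$ preserve semistability and phases.
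\end{itemize}

\subsection{Existence}
The space $\Stab(X)$ is non-empty \cite[Corollary B]{Che}. In fact $Z_{iaH}\in S$ for $a\gg0$. For complex threefolds this is in \cite{OPT}. In general, embed $X$ in $\mathbb P^N$ by $L$. For $a\gg0$, Li's stability condition on $\mathbb P^N$ with charge $-\int e^{-iaH}\ch$ restricts to $X$ \cite{Li2,LLL}. Its semistable objects satisfy $\sum a^{N-j}|H^{N-j}\ch_j|\le C|Z|$, with $C$ independent of $a$ \cite[Lemma 6.6]{LLL}.

The Todd class of the normal bundle is a polynomial in $H$ with constant term one. So on semistable objects the restricted charge $Z$ differs from $Z_{iaH}$ by $O(1/a)|Z|$, and it can be deformed to $Z_{iaH}$, as in \cite[Section 4]{Che}. By \cite[Corollary B]{Che}, the support property for $\Lambda$ holds on the whole component.

\subsection{Some resolutions}
\begin{lem}\label{lem:gen}
(1) A vector bundle is a direct summand in $D^b(X)$ of a bounded complex of sums of powers of $L$ in degrees $\le0$. It is also a summand of such a complex in degrees $\ge0$.

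(2) There are finitely many integers $a_j$ and a finite set of objects with the following property. Every coherent sheaf $G$ is a summand of an iterated extension of $O(\sum_{i,j}h^i(G\otimes L^{a_j}))$ objects from this set.
\end{lem}
\begin{proof}
For (1), truncate a long left resolution of the bundle, or of its dual, and use the vanishing of $\Ext^{>n}$. For (2), truncate a long resolution of the diagonal by sums of bundles $L^a\boxtimes L^a$, and apply the resulting integral functor to $G$.
\end{proof}

\section{Twists of Stability Conditions on Abelian Varieties}

We say that a vector bundle $V$ is \emph{of type} $x\in\NS_\Q(X)$ if, for some isogeny $\pi$, the bundle $\pi^*V$ is filtered by line bundles of class $\pi^*x$. Semihomogeneous bundles of slope $x$ are of type $x$. In particular $[m]_*L^a$ is of type $a H/m^2$.

Given $\sigma$ and $x$, choose $\pi$ such that $\pi^*x$ is the class of a line bundle. Pull $\sigma$ back, twist by this line bundle, and descend. By Section \ref{sec:prelim} this gives $\sigma^x\in\Stab(X)$ with charge $Z\circ e^x$, such that for every $V\ne0$ of type $x$
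$$\phi^\pm_{\sigma^x}(F)=\phi^\pm_\sigma(F\otimes V),\qquad m_{\sigma^x,t}(F)=m_{\sigma,t}(F\otimes V)/\rk V.$$
We have $(\sigma^x)^y=\sigma^{x+y}$, and $\sigma\mapsto\sigma^x$ is a homeomorphism.

\begin{prop}\label{prop:cont}
For a rational ample class $D$, the map $t\mapsto\sigma^{tD}$ extends from $\Q$ to a continuous path $\R\to\Stab(X)$. Consequently $S$ is invariant under $e^x$ for all $x\in\NS_\R(X)$.
\end{prop}
\begin{proof}
We may assume $D=H$. Let $\sigma_s$, for small $s$, be the deformation of $\sigma$ with charge $Z\circ e^{sH}$. For small rational $\eps$ put $\tau_\eps=(\sigma_{-\eps})^{\eps H}$. These stability conditions have charge $Z$ and a common support constant. We show that $\tau_\eps=\sigma$.

Fix $F\in\cP(\phi)$ and a divisor $Y\in|L|$. For $|a|\le m^2$ consider
$$0\to[m]_*L^a\to[m]_*L^{a+1}\to G\to0 .$$
Here $h^i(G\otimes L^{a_j})=h^i(Y,L^{a+1+a_jm^2})=O(m^{2n-2})$. By Lemma \ref{lem:gen}, $m_{\sigma_s,\pm1}(F\otimes G)=O(m^{2n-2})$, uniformly in $s$. The two bundles have rank $m^{2n}$, so
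$$\eps=a/m^2\longmapsto m^{-2n}m_{\sigma_s,\pm1}(F\otimes[m]_*L^a)$$
is Lipschitz, uniformly in $s$. By equicontinuity, $\eps\mapsto m_{\tau_\eps,\pm1}(F)$ is bounded and uniformly continuous.

Boundedness and the support property leave finitely many possibilities for the list of classes and phases of the $\tau_\eps$-HN factors $F_j$ of $F$. So both functions take finitely many values, and are therefore constant. This gives
$$\sum|Z(F_j)|\cosh(\phi_j-\phi)=|Z(F)|\le\sum|Z(F_j)|.$$
Hence $F$ is $\tau_\eps$-semistable of phase $\phi$, and $\tau_\eps=\sigma$.

Thus $\sigma^{\eps H}=\sigma_\eps$ for small rational $\eps$. For real $t$, take $(\sigma_{t-q})^{qH}$ with $q\in\Q$ close to $t$.
\end{proof}

\begin{lem}[Bayer property]\label{lem:Bayer}
If $D$ is rational and ample, then $\phi^\pm_{\sigma^D}\ge\phi^\pm_\sigma$. If $D$ is real and nef, and $v$ is a $\sigma$-semistable class, then
\begin{equation}\label{eq:Bayer}
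\Imm\bigl(Z(Dv)/Z(v)\bigr)\ge0 .
\end{equation}
\end{lem}
\begin{proof}
Let $A\in\cP(\phi,\infty)$ and $F\in\cP(-\infty,\phi]$. The complexes $\mathrm{RHom}(A,F\otimes P)$, for $P\in\widehat X$, lie in positive degrees. They are the derived fibres of a perfect complex on $\widehat X$, which therefore lies in positive degrees. Tensoring it with an ample line bundle $M$ and taking $H^0$ gives $\Hom(A,F\otimes\widehat M)=0$, where $\widehat M$ is the FM transform of $M$.

We can choose $M$ so that $\widehat M$ is of type $-D/N$ for a positive integer $N$. Iterating gives $\phi^+_{\sigma^{-D}}\le\phi^+_\sigma$ for every $\sigma$. Taking orthogonals gives the same for $\phi^-$. Differentiating along the path of Proposition \ref{prop:cont} gives \eqref{eq:Bayer} for rational ample $D$, and the general case is a limit.
\end{proof}

\begin{lem}\label{lem:ray}
Let $w$ be a real functional on $\Lambda$. Suppose that $\liminf w(F)/|Z(F)|\ge0$ along all sequences of $\sigma$-semistable objects with phases tending to $0$. Then $(Z+\lambda w,\cA)$, $\lambda\ge0$, is a path in $\Stab(X)$.
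\end{lem}
\begin{proof}
It suffices to bound the support constant on the part of $[0,\lambda_0]$ over which the path lifts. Put $f_\lambda=f+\lambda w$. Choose $0<\delta<1/2$ such that $f_\lambda\ge m_\sigma/2$ on $\cP[-\delta,\delta]$ for all $\lambda\le\lambda_0$.

Let $F\in\cA$ be semistable for $Z+\lambda w$. Let $A$, $M$, $B$ be its parts in $\cP[1-\delta,1]$, $\cP(\delta,1-\delta)$, $\cP(0,\delta]$. Then
$$f_\lambda(A)\le-m_\sigma(A)/2,\qquad m_\sigma(M)\le g(F)/\sin\pi\delta,\qquad f_\lambda(B)\ge m_\sigma(B)/2.$$
As $A$ is a subobject and $B$ a quotient, semistability forces $A=0$ or $B=0$. So $m_\sigma(A)+m_\sigma(B)\le2|f_\lambda(F)|+2|f_\lambda(M)|$. Hence $\|\ch F\|\le C|(Z+\lambda w)(F)|$, with $C$ independent of $F$ and $\lambda$.
\end{proof}

\begin{cor}\label{cor:I}
The set $\cI(X)$ contains $\int e^D\ch$ for every real divisor class $D$. It contains $D_1D_2\ch_{n-2}$ for all real nef classes $D_1,D_2$.
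\end{cor}
\begin{proof}
It is invariant under real scalars, under $[m]^*$ and under $e^D$. By \eqref{eq:Bayer} and Lemma \ref{lem:ray}, it is invariant under $g\mapsto g\circ D$ for nef $D$. Choose $g\in\Imm S$ with $g(\cO_p)=1$. Then $m^{-2n}g\circ[m]^*$ tends to $\ch_n$.
\end{proof}

\section{Equivalences of Stability Condition Hearts}\label{sec:hearts}

From now on $X$ is complex. For every $\sigma\in\Stab(X)$, the skyscraper sheaves are stable of a common phase $\phi_{\rm pt}$ \cite[Theorem 1.1]{FLZ}. Applying this to $\Psi\cdot\sigma$ shows that $\cO_X$ is always stable.

\subsection{The derived category of a heart}

\begin{lem}\label{lem:phase}
For $x\in\NS_\Q(X)$, the polynomial $Z(e^{x+tH})$ has $n$ roots $t_j$, all in the upper half plane. Bundles of type $x$ are semistable of phase $\phi_{\rm pt}-n+\frac1\pi\sum\arg t_j$.
\end{lem}
\begin{proof}
Replacing $\sigma$ by $\sigma^x$, assume $x=0$. Let $\theta(t)$ be the phase of $\cO_X$ for $\sigma^{tH}$. Then $\pi\theta$ is a continuous argument of $Z(e^{tH})$, a polynomial of degree $n$ without real roots.

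The bundles $\Psi(L^m)$ and $\Psi(L^{-m})[n]$ are of types $\mp\widehat H/m$, where $\widehat H$ is the dual ample class. By Proposition \ref{prop:cont}, their phases for $\Psi\cdot\sigma$ tend to that of $\cO_{\widehat X}=\Psi(\cO_0)$. So $\theta(+\infty)=\phi_{\rm pt}$ and $\theta(-\infty)=\phi_{\rm pt}-n$. Both claims follow.
\end{proof}

\begin{prop}\label{prop:faithful}
The realization functor $D^b(\cA)\to D^b(X)$ is an equivalence.
\end{prop}
\begin{proof}
After a shift, $\phi_{\rm pt}\in(0,1]$. Then $L^m\in\cA$ for $m\gg0$ by Lemma \ref{lem:phase}. By Lemma \ref{lem:gen}(1), $V\otimes L^m\in\cA$ for any given vector bundle $V$ and $m\gg0$.

Let $E,F\in\cA$. Represent a morphism $E\to F[k]$ by a chain map of bounded complexes of vector bundles. Tensor it with the Koszul resolution
$$\cO_X\simeq\bigl[(L^m)^{\oplus(n+1)}\to\dots\to L^{(n+1)m}\bigr].$$
For $m\gg0$ this is a chain map of bounded complexes of sheaves that lie in $\cA$. So the morphism comes from $D^b(\cA)$. Thus $\Ext^k_\cA(E,F)\to\Hom(E,F[k])$ is surjective for all $k$, which implies the claim \cite[3.1.16]{BBD}.
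\end{proof}

\subsection{Comparing two hearts}

\begin{lem}\label{lem:compare}
Let $\cA,\cA'$ be the hearts of $\sigma,\sigma'\in\Stab(X)$. Suppose that both contain the skyscraper sheaves, and that $\cA\cap\cA'[\pm1]=0$. Then $\cA=\cA'$.
\end{lem}
\begin{proof}
Pull both stability conditions back by $[m]$, for $m\gg0$. By Proposition \ref{prop:cont} and Lemma \ref{lem:Bayer}, both then satisfy
\begin{equation}\label{eq:res}
\cP(\phi)\otimes L^{-1}\subset\cP[\phi-1,\phi].
\end{equation}
Choose smooth $X=Y_0\supset\dots\supset Y_n$, each cut out in the previous one by a section of $L$. By Section \ref{sec:prelim}, both stability conditions restrict to every $Y_j$. The restrictions satisfy \eqref{eq:res} and the hypotheses of the lemma.

On objects with finite support both t-structures are the standard one. So by induction we may assume that they agree on $Y'=Y_{j+1}$, and we compare them on $Y=Y_j$.

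Let $0\ne F\in D'^{\le0}$, and let $B[-k]$ be its top cohomology with respect to $\cA$. Let $T$ be the cone of $B\otimes L^{-1}\to B$, which is the derived restriction of $B$ to $Y'$. If this is zero, then $B$ has finite support, and we take $T=B$ instead. In both cases $B\to T$ is non-zero. Moreover $T\in D^{\ge-1}$ by \eqref{eq:res}, and $T\in D'^{\ge-1}$ by induction.

Since $\Hom((\tau_{<k}F)[1],T[-k])=0$, the composite $F\to B[-k]\to T[-k]$ is non-zero. Hence $k\le1$. So $D'^{\le0}\subset D^{\le1}$, and by symmetry $D^{\le0}\subset D'^{\le1}$.

Suppose $k=1$. The triangle $F\to B[-1]\to(\tau_{\le0}F)[1]$ shows that $B[-1]\in D'^{\le0}$. Also $B[-1]\in D^{\ge1}\subset D'^{\ge0}$. So $B\in\cA\cap\cA'[1]$, a contradiction. Thus $D'^{\le0}\subset D^{\le0}$, and equality holds by symmetry.
\end{proof}

If $Z=Z'$, the condition $\cA\cap\cA'[\pm1]=0$ is automatic. So $\sigma$ is determined by $(Z,\phi_{\rm pt})$, and $\Stab(X)\to S$ is a Galois covering with group generated by $[2]$. The object $\Phi_\cE^{-1}(\cO_y)[-n]$ is a bundle of type $-D_X$. Lemma \ref{lem:phase} therefore gives
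\begin{equation}\label{eq:action}
\Phi_\cE\cdot(Z,\phi_{\rm pt})=\Bigl(Z\circ\Phi_\cE^{-1},\ \phi_{\rm pt}+\frac1\pi\sum\arg t_j\Bigr),
\end{equation}
where the $t_j$ are the roots of $Z(e^{-D_X+tH})$.

\subsection{A uniform rate for the phases}
Put $H'=\Psi^{-1}\circ\widehat H\circ\Psi$ and $\xi=H+H'$, as operators on $\Lambda_\R$. Under Mukai's action of $\mathrm{SL}_2$ \cite{Be}, $e^{tH}$ and $e^{tH'}$ correspond to $\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\-t&1\end{smallmatrix}\right)$. The results of the previous section apply to twists by $H'$ through $\Psi$.

\begin{prop}\label{prop:speed}
For each $\sigma$ there is $c>0$ such that $\Imm(Z(\xi v)/Z(v))\ge c$ for all $\sigma$-semistable classes $v$.
\end{prop}
\begin{proof}
Let $\mathcal C$ be the compact set of limits of $\ch(F_i)/f(F_i)$, where the $F_i$ are semistable with phases tending to $0$. On $\mathcal C$ we have $f=1$, $g=0$, $g\circ H\ge0$ and $g\circ H'\ge0$. If the claim fails, then after rotating $\sigma$ the last two functionals have a common zero on $\mathcal C$. So they both vanish at some extreme point $v\in\mathcal C$ of its convex hull. Fix a sequence $F_i$ for $v$.

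\emph{Step 1: $Hv=H'v=0$.} Let $w$ be a real functional, and deform $g$ to $g_\eps=g+\eps w$. Give each HN factor $E$ of $F_i$ for the deformed stability condition the position $\ch(E)/f(E)$ and the weight $f(E)/f(F_i)$. A subsequence of these probability measures converges to a measure $\mu_\eps$ with barycentre $v$. By \eqref{eq:Bayer}, on its support
$$g_\eps(y)=O(\eps),\qquad g_\eps(Hy)\ge f(Hy)g_\eps(y).$$
As $\eps\to0$ the supports accumulate in the convex hull of $\mathcal C$. Since $v$ is extreme, $\mu_\eps$ tends to the Dirac measure at $v$. Integrating the inequality gives
$$\eps\, w(Hv)\ge\eps\, f(Hv)\,w(v)+o(\eps).$$
As $w$ is arbitrary, $Hv=f(Hv)v$. But $H$ is nilpotent, so $Hv=0$. Likewise $H'v=0$.

\emph{Step 2.} Let $\tau$ be obtained from $\sigma$ by successive positive rational twists by $H$ and $H'$. Its charge takes the value $1$ at $v$. We claim that
\begin{equation}\label{eq:conc}
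m_{\tau,1}(F_i)+m_{\tau,-1}(F_i)\le(2+o(1))f(F_i).
\end{equation}
This holds for $\sigma$. Suppose that it holds for $\tau$, and let $\tau'$ be a further positive twist which moves phases by less than $1/4$ and changes masses by a bounded factor.

Since $m_\tau(F_i)\ge(1-o(1))f(F_i)$, we can discard $\tau$-HN factors contributing $o(f(F_i))$ to \eqref{eq:conc} so that the remaining ones have phases tending to $0$. By Lemma \ref{lem:Bayer}, the $\tau'$-HN factors of the remaining ones have phases in $[-o(1),\frac14+o(1)]$. Their total charge is $(1+o(1))f(F_i)$. Taking real and imaginary parts shows that their total mass is $(1+o(1))f(F_i)$ and concentrates at phase $0$. Subadditivity gives \eqref{eq:conc} for $\tau'$. By Proposition \ref{prop:cont} any twist is a composite of such small ones, so the claim follows.

Now $(e^He^{H'})^6=1$. So the corresponding twelve twists add a fixed even integer to all phases. This integer is positive, since the phase of $\cO_X$ never decreases and increases under a twist by $H$. This contradicts \eqref{eq:conc}.
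\end{proof}

Applying Lemma \ref{lem:ray} to $w=g\circ\xi-cf$ gives the following.

\begin{cor}\label{cor:segment}
If $f+ig\in S$, then the segment from $f+ig$ to $g\circ\xi+ig$ lies in $S$.
\end{cor}

\begin{thm}\label{thm:Im}
Two stability conditions $\sigma,\sigma'$ on $X$ have the same heart up to an even shift if and only if $g'\in\R_{>0}\,g$.
\end{thm}
\begin{proof}
Suppose $g'=g$. Shift both so that $\cA$ contains the skyscraper sheaves, and let $\cA'[k]$ contain them too. For $m\gg0$ both hearts contain $L^m$, and $g(L^m)>0$. So $k$ is even, and we may take $k=0$. A non-zero $B\in\cA\cap\cA'[\pm1]$ has $g(B)=0$. It is therefore semistable of odd phase for $\sigma$ and of even phase for $\sigma'$. Proposition \ref{prop:speed} gives both $g(\xi\ch B)<0$ and $g(\xi\ch B)>0$. So there is no such $B$, and Lemma \ref{lem:compare} applies.

Conversely, suppose $\cA=\cA'$. For small rational $\eps$, let $T_\eps$ be the composite of two functors: tensoring with a bundle of type $\eps H$, and the $\Psi$-conjugate of tensoring with a bundle of type $\eps\widehat H$. The phases of $T_\eps F$ are those of $F$ for a small deformation $\sigma_\eps$, with charge $Z\circ(1+\eps\xi+O(\eps^2))$.

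Let $F\in\cP(\phi)$ and $\eps>0$. The last $\sigma_\eps$-HN factor of $F$ is a quotient of $F$ in $\cP(\phi-\frac12,\phi+\frac12]$, so its $\sigma$-phases are at least $\phi$. By Proposition \ref{prop:speed}, its $\sigma_\eps$-phase is at least $\phi+c\eps/2\pi$. The dual statement holds for $-\eps$. So if $|\phi|<c\eps/2\pi$, then $T_\eps F\in\cA$ and $T_{-\eps}F\in\cA[-1]$. As $g'\ge0$ on $\cA$, we get $g'(F)/|Z(F)|\to0$ when $\phi\to0$. By Lemma \ref{lem:ray},
$$Z+\lambda g'+\mu g\in S\qquad\text{for all }\lambda,\mu\in\R.$$

By Lemma \ref{lem:phase}, $g$ vanishes at $n$ distinct points of the real rational normal curve formed by the $e^{tH}$ and the point class. No element of $S$ vanishes at a point of this curve, so $g'$ vanishes at these $n$ points too. Hence, for some $\mu$, the functional $w=g'-\mu g$ vanishes on all powers of $L$.

Let $V$ be a vector bundle. Powers of $L$ are always semistable. So Lemma \ref{lem:gen}(1) and subadditivity give $|W(V)|\le\sum_j|W(L^{b_j})|$ for all $W\in S$, with a finite list of $b_j$ depending only on $V$. Taking $W=Z+\lambda w$ with $\lambda\to\infty$ gives $w(V)=0$. So $g'=\mu g$, and $\mu>0$.
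\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hearts}]
By Proposition \ref{prop:faithful}, an equivalence $\cA\to\cA'$ extends to an exact equivalence $D^b(X)\to D^b(Y)$. This is an FM transform by Orlov's theorem \cite{Or}. Part (2) is Theorem \ref{thm:Im}.
\end{proof}

\section{Central Charges under the Cohomological FM Transforms}\label{sec:model}

\subsection{A matrix model}
Using $H$, identify $J=\NS_\R(X)$ with a Jordan algebra of Hermitian $n\times n$ matrices. Then $H=1$ and $x^n=H^n\det x$. Let $G\subset\mathrm{GL}(\Lambda_\R)$ be generated by the twists $e^D$ on $X$ and the $\Psi$-conjugates of the twists on $\widehat X$. It preserves the Mukai pairing, and it preserves $S$ by Proposition \ref{prop:cont}.

Under the identification by the polarization, $\Psi(e^x)$ is a constant multiple of $\det(x)e^{-x^{-1}}$. So the generators of $G$ act on exponentials as the matrices $\left(\begin{smallmatrix}1&D\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\-D&1\end{smallmatrix}\right)$, $D\in J$, through the rule
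$$\begin{pmatrix}a&b\\c&d\end{pmatrix}e^x=\det(cx+d)\,e^{(ax+b)(cx+d)^{-1}}.$$

Let $\cD=\{W\in J_\C:\|W\|<1\}$, for the operator norm, and let $\Sigma$ be the set of unitary elements of $J_\C$. Put
$$e(W)=\det(1+W)\exp\bigl(-i(1-W)(1+W)^{-1}\bigr)\in\Lambda_\C,\qquad P_Z(W)=Z(e(W)).$$
The class $e(W)$ is polynomial in $W$ and never zero. The $[e(W)]$ with $W\in\cD$ are the $[e^{B-i\omega}]$ with $\omega$ ample. Those with $W\in\Sigma$ form the projectivization of $\Gamma$, and $W=-1$ gives the point class.

We use the following standard facts on tube domains \cite[Chapter X]{FK}.
\begin{itemize}
\item $G$ acts transitively on $\cD$, through the identity component of its automorphism group. It also acts transitively on the Shilov boundary $\Sigma$.
\item The stabilizer $K$ of $0$ acts through a compact group of maps $e(W)\mapsto\zeta e(aWb)$, with $a,b$ unitary and $\zeta^2\det(ab)=1$.
\item Fix a Jordan frame $c_1,\dots,c_r$. Every $W\in J_\C$ is a $K$-translate of some $\sum s_jc_j$ with $s_j\ge0$.
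\end{itemize}
In particular $G$ is transitive on the classes $[e^\Omega]$. Since $Z_{iaH}\in S$, all $Z_\Omega$ lie in $S$, and this defines $\sigma_\Omega$.

Direct computation gives
$$e^{\theta\xi}e(W)=e^{in\theta}e(e^{-2i\theta}W),\qquad P_{\overline Z}(W)=\det W\cdot\overline{P_Z((W^*)^{-1})}.$$
So conjugation exchanges the terms of degrees $k$ and $n-k$. Also $P_{Z_\Omega}$ is a non-zero multiple of $\det(1+AW)$, where $A=(\Omega+i)^{-1}(\Omega-i)\in\cD$. We write $Z_0$ for the multiple of $Z_{iH}$ with $P_{Z_0}=1$.

\begin{lem}\label{lem:unique}
For $n\ge3$, the heart $\cP_\Omega(\psi,\psi+1]$ determines $(\Omega,\psi)$.
\end{lem}
\begin{proof}
Suppose that two such hearts agree. By Theorem \ref{thm:Im}, and after applying an element of $G$, we get an identity
$$\alpha+\bar\alpha\det W=\alpha'\det(1+AW)+\bar\alpha'\det(W+A^*)$$
with $\alpha'\ne0$ and $A\in\cD$. The linear terms give $\alpha'A=-\bar\alpha'\adj(A^*)$. So $\|A\|\le\|A\|^{n-1}$, and $A=0$. Thus $\Omega$ is determined. The imaginary part then determines $\psi$ modulo $2$, and the heart fixes the shift.
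\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:FM}]
Put $\Omega''=D_Y-u^\vee$. By \eqref{eq:FM}, the charge of $\Phi_\cE\cdot\sigma_\Omega$ is a multiple of $Z_{\Omega''}$. Its twist by $\Ree\Omega''$ lies in $S(Y)$, so $\Imm\Omega''$ is ample by Lemma \ref{lem:phase}. The roots in \eqref{eq:action} are the eigenvalues of $u$. Hence $\Phi_\cE[k](\cA_\Omega)=\cP_{\Omega''}(\psi,\psi+1]$ with $\psi=k-\Arg(u)/\pi$. Now apply Lemma \ref{lem:unique}.
\end{proof}

\subsection{A normal form}
For the rest of the paper, assume that $\Lambda_\Q$ is generated by divisors. For threefolds this follows from the hard Lefschetz theorem. Then $Z\mapsto P_Z$ identifies $\Hom(\Lambda,\C)$ with the span of the polynomials $\det(1+AW)$, $A\in J_\C$. The set $U=U(X)$ consists of the polynomials with no zero on $\overline\cD$. The homotopy $P(sW)$, $0\le s\le1$, retracts it onto $\C^\times Z_0$.

\begin{lem}\label{lem:U}
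$U$ is a connected component of $\{Z:P_Z\text{ has no zero on }\Sigma\}$, and $S\subset U$.
\end{lem}
\begin{proof}
Suppose that $P_Z$ has no zero on $\Sigma$. For real $B$ and ample $\omega$, the polynomial $Z(e^{B+t\omega})$ has degree $n$ and no real root. The number of its roots in the upper half plane is independent of $(B,\omega)$ and locally constant in $Z$. It equals $n$ exactly when $P_Z$ has no zero on $\cD$. In that case the maximum principle for $1/P_Z(sW)$, with $s\to1$, gives $|P_Z|\ge\min_\Sigma|P_Z|$ on $\overline\cD$. So $Z\in U$.

An element of $S$ has no zero on $\Sigma$, which is the $G$-orbit of the point class. It lies in $U$ by Lemma \ref{lem:phase}.
\end{proof}

\begin{prop}\label{prop:normal}
Let $n\ge3$, $Z\in U$ and $g=\Imm Z$.
\begin{enumerate}
\item There is $c>0$ such that $|P_g(W)|\ge c(1-s_{\min})$ on $\cD$, where $s_{\min}$ is the least singular value of $W$.
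\item For some $\gamma\in G$, a positive multiple of $g\circ\gamma$ equals $\Ree Z_0+\beta$, where $P_\beta$ has only terms of degrees $2,\dots,n-2$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The function $\varphi=P_{\overline Z}/P_Z$ is holomorphic near $\overline\cD$. On $\Sigma$ it equals $\det W\cdot\overline{P_Z}/P_Z$. Consider it on a polydisc $W=k\sum w_jc_j$, with $k\in K$, and fix an index $l$.

If $|w_j|=1$ for all $j\ne l$, then $\varphi$ is a Blaschke product in $w_l$ of degree $\rk c_l>0$. By compactness, its modulus at $w_l=0$ is at most some $\kappa<1$, independent of all choices. The Schwarz-Pick lemma gives
$$1-|\varphi|\ge\tfrac12(1-\kappa)(1-|w_l|).$$
By the maximum principle this holds on the whole polydisc. Finally $2|P_g|\ge|P_Z|(1-|\varphi|)$.

(2) Consider $N(W)=|P_g(W)|^2/\det(1-W^*W)$. The denominator is a constant multiple of the Mukai pairing of $e(W)$ with its conjugate. So the construction of $N$ is $G$-equivariant. Since $n\ge3$, the denominator is at most $2^n(1-\|W\|)(1-s_{\min})^2$. By (1), $N$ is positive and tends to infinity at the boundary of $\cD$.

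Use $G$ to move a minimum of $N$ to $0$. Then $P_g(0)\neq0$ and $P_g$ has no linear term. As $g$ is real, it has no term of degree $n-1$ either. A rotation $e^{\theta\xi}$ makes $P_g(0)$ positive.
\end{proof}

\section{Stability Manifolds of Abelian Threefolds}

\begin{prop}\label{prop:pencil}
Let $Z$ lie in the closure of $S$, and suppose that $\Imm(\zeta Z)\in\Imm S$ for all $\zeta\in\C^\times$. Then $Z\in S$.
\end{prop}
\begin{proof}
It suffices to bound the support constant of $\sigma'=(Z',\cP')$ uniformly for $Z'\in S$ near $Z$. Put $g_\psi=\Imm(e^{-i\pi\psi}Z')$. Lifting the segments of Corollary \ref{cor:segment} gives a continuous family $\tau_\psi$ with charge $g_\psi\circ\xi+ig_\psi$ and heart $\cP'(\psi,\psi+1]$. By the hypothesis and the same corollary, these charges lie in a fixed compact subset of $S$. So there is an integer $N$, independent of $Z'$ and $\psi$, such that the slicings of $\tau_\psi$ and $\tau_{\psi+1/N}$ have distance less than $1/4$, and $m_{\tau_\psi}\le2m_{\tau_{\psi+1/N}}$.

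Let $F\in\cP'(\phi)$, and write $\tau_{(j)}=\tau_{\phi-1+j/N}$ for $0\le j\le N$. The $\tau_{(j)}$-phases of $F$ lie in $[0,1]$, and the imaginary part of its charge is at most $|Z'(F)|$. The object $F$ has phase $1$ for $j=0$ and phase $0$ for $j=N$.

Let $A_j\to F$ be the part with $\tau_{(j)}$-phases greater than $1/2$, and let $a_j$ be its $\tau_{(j)}$-mass. The cone of $A_{j+1}\to F$ has $\tau_{(j)}$-phases less than $3/4$. So $F$ and $A_{j+1}$ have the same $\tau_{(j)}$-HN factors of phase at least $3/4$, and these have mass at most $2a_{j+1}$. The factors of $F$ with phases in $(1/2,3/4)$ have mass at most $\sqrt2|Z'(F)|$. Thus
$$a_j\le2a_{j+1}+2|Z'(F)|,\qquad a_N=0.$$
Hence $m_{\tau_{(0)}}(F)=a_0\le2^{N+1}|Z'(F)|$. The $\tau_\psi$ have a common support constant, so we are done.
\end{proof}

\begin{cor}\label{cor:reduce}
If $\Imm Z\in\Imm S$ for every $Z\in U$, then $\Stab(X)$ is the universal cover of $U$.
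\end{cor}
\begin{proof}
The set $S$ is non-empty, open and closed in $U$, so $S=U$. The loop $e^{i\theta}Z_0$ generates $\pi_1(U)=\Z$, and its monodromy generates the covering group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:stab} for threefolds]
Here $\beta=0$ in Proposition \ref{prop:normal}. So for $Z\in U$ we have $\Imm Z=\Imm(\zeta Z_\Omega)$ for some $\zeta\in\C^\times$ and some $\Omega$. Corollary \ref{cor:reduce} applies. The statement on hearts follows from Theorem \ref{thm:Im} and Lemma \ref{lem:unique}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BG}, assuming $S=U$]
Rotate so that $\phi=0$. The cone in question is closed, since $Z$ has no zero on $\Gamma\setminus\{0\}$. Let $w$ be a real functional that is non-negative on it. For $\lambda\ge0$, the charge $Z+\lambda w$ has no zero on $\Gamma\setminus\{0\}$, so it lies in $U$ by Lemma \ref{lem:U}. This path lifts to $\Stab(X)$ with a constant heart, which contains $F[1]$. So $Z(F)+\lambda w(F)>0$ for all $\lambda\ge0$, and $w(F)\ge0$.
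\end{proof}

\section{Stability Manifolds of Abelian Fourfolds}

\subsection{Reduction modulo a prime}
Spread $X$ out to a polarized abelian scheme over a finitely generated subring of $\C$. A \emph{specialization} is a geometric fibre over a closed point.

Given such a point, dominate its local ring by a discrete valuation ring, enlarge the residue field to its algebraic closure $k$, and complete. The fraction field of the resulting ring $R$ has algebraic closure isomorphic to $\C$ over the original subring. So we obtain an abelian scheme $\mathcal X/R$ with geometric generic fibre $X$, whose special fibre $X_k$ is defined over $\overline{\mathbb F}_p$. Numerical and homological equivalence agree on $X$, so there is a specialization map $\Lambda(X)\to\Lambda(X_k)$. It preserves the Euler form and is therefore injective.

\begin{prop}\label{prop:lift}
Restriction to $\Lambda(X)$ maps $S(X_k)$ into $S(X)$, and hence $\cI(X_k)$ into $\cI(X)$.
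\end{prop}
\begin{proof}
Let $(Z,\cQ)\in\Stab(X_k)$. A \emph{model} of $F\in D^b(X)$ is an extension of $F$ to a perfect complex $\cM$ on $\mathcal X$, after a finite extension of $R$. Let $\cP(\phi)$ consist of the objects having a model with $\cM_k\in\cQ(\phi)$. The vanishing of Homs follows from semicontinuity, and the support property is inherited.

It remains to show that if $\cM_k\in\cQ[a,\infty)$, then $F$ has an HN filtration with phases at least $a$. We use induction on the mass of $\cM_k$, which lies in a discrete set.

Let $A\to\cM_k\to B$ be the triangle in which $B$ is the last HN factor, of phase $\psi$. Let $\cM'$ be the fibre of the induced map from $\cM$ to the pushforward of $B$. It is again a model, and there is a triangle
$$B\to\cM'_k\to A\xrightarrow{\ \eta\ }B[1],$$
in which $\cM_k'\to A\to\cM_k$ is the natural map. So the mass and $\phi^+$ do not increase, and $\phi^-$ does not decrease. In the heart $\cQ(\psi,\psi+1]$, the cokernel of $H^0(A)\to B[1]$ is the shift of the phase $\psi$ part of $\cM'_k$. This has smaller mass than $B$ unless $\eta=0$.

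Iterate this construction. By the support property only finitely many pairs $(\psi,m(B))$ can occur. So after replacing $\cM$ we have $\eta=0$ at every step. If $A=0$ we are done. Otherwise the special fibres of the tower $\dots\to\cM''\to\cM'\to\cM$ form a pro-object isomorphic to $A$.

Restriction to $X_k$ commutes with homotopy limits, because it is the cone of a uniformizer. So the homotopy limit of the tower restricts to $A$, and is therefore perfect on each infinitesimal neighbourhood of $X_k$. Grothendieck existence for complexes \cite[Proposition 3.6.1]{Lie} and the theorem on formal functions give a map $\mathcal N\to\cM$ of perfect complexes that restricts to $A\to\cM_k$. The generic fibre of its cone lies in $\cP(\psi)$. By induction, the generic fibre of $\mathcal N$ has an HN filtration with phases greater than $\psi$.
\end{proof}

By Tate's theorem \cite{Ta}, $\End(X_k)_\R$ is a product of algebras $M_r(\C)$ and $M_r(\mathbb H)$ with $\sum r=n$. The space $J_k=\NS_\R(X_k)\supset J$ consists of its Hermitian elements, and $x^n/H^n$ is the ordinary or Moore determinant. In particular, primitive idempotents of $J_k$ have rank one.

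\subsection{Reduction to a convexity statement}
Let $n=4$. Let $\mathcal R$ be the space of real functionals $\beta$ for which $P_\beta$ is homogeneous of degree two; we write $\beta(W)$ for $P_\beta(W)$. These are the charges of degree two that are real-valued on
$$\Sigma_1=\{W\in\Sigma:\det W=1\}.$$
They satisfy $\beta\circ\xi=0$. Put $\|\beta\|=\max_{\Sigma_1}|\beta|$, and
$$\cB=\{\beta\in\mathcal R:\Ree Z_0+\beta\in\cI(X)\}.$$
Thus $\beta\in\cB$ means that the polynomial $1+2\beta(W)+\det W$ represents an element of $\cI(X)$. The set $\cB$ is invariant under the group $K_1$ of maps $W\mapsto aWb$ from $K$ with $\det(ab)=1$. Taking $W\mapsto iW$ shows that $\cB=-\cB$.

\begin{lem}\label{lem:ineq}
Let $\sigma_0$ have charge $Z_0$. If $\beta\in\cB$ and $F$ is $\sigma_0$-semistable, then $|\beta(F)|\le|Z_0(F)|$.
\end{lem}
\begin{proof}
We may assume that $F$ is stable. Choose $\theta$ such that $Z_1=Z_0\circ e^{\theta\xi}=e^{4i\theta}Z_0$ is positive on $F$. Write $\Ree Z_1+\beta=\lim f_j$ with $f_j\in\Imm S$, and put $g_j=-f_j\circ\xi/4$. Then $g_j\to\Imm Z_1$, and $f_j+ig_j\in S$ by Corollary \ref{cor:segment}. After composing with rotations $e^{\theta_j\xi}$, where $\theta_j\to0$, we have $g_j(F)=0$.

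The charges $g_j\circ\xi/4+ig_j$ tend to $Z_1$. So for large $j$, the object $F$ is stable of phase $0$ for a stability condition with imaginary part $g_j$. Theorem \ref{thm:Im} gives $f_j(F)>0$. Hence $\beta(F)\ge-|Z_0(F)|$, and the same holds for $-\beta$.
\end{proof}

\begin{prop}\label{prop:convex}
If $X$ satisfies $(*)$, the closed convex hull of $\cB$ contains the unit ball of $\mathcal R$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:stab} for fourfolds, assuming Proposition \ref{prop:convex}]
By Corollary \ref{cor:reduce} and Proposition \ref{prop:normal}, we must show that $g=\Ree Z_0+\beta$ lies in $\Imm S$ whenever it is the imaginary part of an element of $U$.

For $W\in\Sigma_1$ we have $2P_g(zW)=1+2\beta(W)z^2+z^4$. By Proposition \ref{prop:normal}(1), this polynomial has no root in the open unit disc and no multiple root on the circle. So $\|\beta\|<1$, and $\beta=s\beta'$ with $0\le s<1$ and $\|\beta'\|\le1$.

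By Proposition \ref{prop:convex} and Lemma \ref{lem:ineq}, we can apply Lemma \ref{lem:ray} to $\sigma_0$ and $w=\Ree Z_0+\beta'$. Taking $\lambda=s/(1-s)$ shows that a positive multiple of $g$ is the real part of an element of $S$. So $g\in\Imm S$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:convex}}
By Albert's classification, the simple factors of $J$ are of the form $\Sym_r(\R)$ or $\Herm_r(\C)$. The algebra $\Herm_2(\mathbb H)$ does not occur, because no simple complex abelian surface has type III. Our formulas depend only on the Jordan algebra and its determinant. So we may realize $J$ by block diagonal matrices, with some blocks repeated. The group $K$ acts on each simple factor by all unitary maps $W\mapsto aWb$, where $b=a^T$ in the symmetric case.

Let $\delta_{jl}$ be the principal $2\times2$ minor with indices $j,l$. Suppose that no block of size two is repeated. Splitting the repeated blocks of size one in $J_k$, we can regard the diagonal matrix units $c_1,\dots,c_4$ as nef classes on any specialization. The polynomial of $(c_1+c_2)(c_3+c_4)\ch_2$ is a non-zero real multiple of $1-\delta_{12}-\delta_{34}+\det W$. So Corollary \ref{cor:I} and Proposition \ref{prop:lift} give, as functions on $\Sigma_1$,
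\begin{equation}\label{eq:minor}
\Ree\delta_{jl}\in\cB\qquad(j\ne l).
\end{equation}
There are three cases.

\medskip\noindent\emph{Case 1: some block of size one is not repeated.}
Write $J=J'\oplus\R$ and $W=W'\oplus w$. On $\Sigma_1$ we have $\adj W'=(wW')^*$. So every $\beta\in\mathcal R$ has the form $\Ree\tr(MwW')$ there, with $M\in J'_\C$. Using $K_1$, make $M$ diagonal with entries $m_j\ge0$. Then $\beta=\sum m_j\Ree\delta_{j4}$ and $\sum m_j=\beta(1)\le\|\beta\|$. We conclude by \eqref{eq:minor}.

\medskip\noindent\emph{Case 2: $W=W_1\oplus W_2$, where each $W_i$ is a block of size two or a scalar $2\times2$ matrix.}
Let $V_i\subset\mathbb H=\R\cdot\mathrm{SU}(2)$ be the real span of the possible $W_i$ that lie in $\mathrm{SU}(2)$. It has dimension $1$, $3$ or $4$, and we assume $\dim V_2\le\dim V_1$.

If $W_1$ and $W_2$ are independent, then $\Sigma_1$ consists of the pairs $(e^{i\theta}y_1,e^{-i\theta}y_2)$, with $y_i\in V_i$ unit vectors. On it
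$$\beta=\Ree(me^{2i\theta})+b(y_1,y_2),\qquad\|\beta\|=|m|+\|b\|,$$
where $m\in\C$, and $b$ is a real bilinear form with operator norm $\|b\|$. The first term is covered by \eqref{eq:minor} and $K_1$. If $W_1=W_2$ on $J$, then $\beta=b(y,y)$ with $b$ symmetric and $\|b\|=\|\beta\|$.

In both situations, convexity reduces us to forms $b$ whose singular values all equal one. The group $K_1$ acts through the special orthogonal groups of the $V_i$. So, up to $K_1$ and a sign, we need only show that
\begin{equation}\label{eq:mixed}
\tfrac12\tr\bigl(W_1\varphi(W_2)\bigr)\in\cB
\end{equation}
for each isometry $\varphi$ of $\mathbb H$ that fixes $1$, extended $\C$-linearly to $M_2(\C)$. Such a $\varphi$ is a unitary conjugation, possibly composed with transposition.

If $\dim V_2=1$, then \eqref{eq:mixed} is \eqref{eq:minor}. Otherwise, by $(*)$, either $X$ has a supersingular specialization or $X$ is isogenous to some $E_1^2\times E_2^2$. If both curves have complex multiplication, a prime that is inert in both fields gives a supersingular specialization. If not, then $W_2$ is symmetric. In that case we specialize to $\overline\Q$ and use Charles' theorem \cite[Theorem 1.1]{Cha}, which says that two elliptic curves over a number field have geometrically isogenous reductions at infinitely many primes.

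So we may assume that $J_k=\Herm_4(\mathbb H)$, or that $J_k=\Herm_4(\C)$ and $W_2$ is symmetric. After a unitary change of basis the inclusion $J\subset J_k$ is $x_1\oplus\varphi(x_2)$, since transposition is conjugation by the quaternion $j$. Take $D=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)\in J_k$. The polynomial of $\int e^D\ch$ is a positive multiple of
$$\det\bigl(1+W_1\varphi(W_2)\bigr)=1+\tr\bigl(W_1\varphi(W_2)\bigr)+\det W.$$
Corollary \ref{cor:I} and Proposition \ref{prop:lift} now give \eqref{eq:mixed}.

\medskip\noindent\emph{Case 3: $J=\Herm_4(\K_0)$, with $\K_0=\R$ or $\C$.}
Choose a specialization with $J_k=\Herm_4(\K)$ and $\K\supsetneq\K_0$. For $\K_0=\R$ any specialization will do. For $\K_0=\C$, the fourfold is isogenous to a power of an elliptic curve with complex multiplication, and we take a supersingular one.

Choose $j\in\K$ with $j^2=-1$ and $ja=\bar aj$ for $a\in\K_0$. Let $B$ be the skew matrix of $\eta=e_1\wedge e_2+e_3\wedge e_4$, and put $D=jB\in J_k$. Its matrix square is $1$, so $H\pm D$ are nef. Write $\rho(x)=\bigwedge^2x$ and $q(x)=\eta\wedge\rho(x)\eta$.

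For $x\in J$, the square of $\det(x+tD)$ is the determinant of $\left(\begin{smallmatrix}x&tB\\-tB&x^T\end{smallmatrix}\right)$. Hence
$$\det(x+tD)=\mathrm{Pf}(t^2B-xBx^T)=t^4-t^2q(x)+\det x.$$
Up to positive constants, $\int e^D\ch$ and $(H+D)(H-D)\ch_2$ therefore take the values $1-q(x)+\det x$ and $\tr\rho(x)+q(x)$ on $e^x$. Substitute $x=-i(1-W)(1+W)^{-1}$ and multiply by $\det(1+W)$. The two polynomials become
$$4\bigl(1+q(W)+\det W\bigr),\qquad-8\bigl(1+\tfrac12(q(W)-\tr\rho(W))+\det W\bigr).$$

The representation $\rho$ maps $\mathrm{SU}(4)$ onto $\mathrm{SO}(6)$, acting on a real form of $\bigwedge^2\C^4$ with the wedge pairing. Write $A=\rho(W)$ in an orthonormal basis beginning with $\eta/\sqrt2$. By Corollary \ref{cor:I} and Proposition \ref{prop:lift}, $\cB$ contains
\begin{equation}\label{eq:facets}
A_{11}\qquad\text{and}\qquad\tfrac14(A_{11}-A_{22}-\dots-A_{66}).
\end{equation}
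By the bipolar theorem, it remains to show that a point of $\mathcal R^*$ on which all elements of $\cB$ are at most $1$ lies in the convex hull of $\rho(\Sigma_1)$.

If $\K_0=\C$, then $\mathcal R^*=M_6(\R)$, $\rho(\Sigma_1)=\mathrm{SO}(6)$, and $K_1$ acts through $\mathrm{SO}(6)\times\mathrm{SO}(6)$. So we may take $A$ diagonal, with entries $a_i$. The translates of \eqref{eq:facets} give $|a_i|\le1$, and $\sum\epsilon_ia_i\le4$ for all signs $\epsilon_i$ with product $-1$. These inequalities cut each odd vertex off the cube along the hyperplane through its neighbours. What remains is the convex hull of the even vertices, which are the diagonal elements of $\mathrm{SO}(6)$; compare \cite{Ho}.

If $\K_0=\R$, then $\Sigma_1=\{aa^T:a\in\mathrm{SU}(4)\}$. Compose $A$ with the Hodge star, which fixes $\eta$. This identifies $\mathcal R^*$ with the traceless symmetric $6\times6$ matrices, and $\rho(\Sigma_1)$ with those having eigenvalues $(1,1,1,-1,-1,-1)$. The group $K_1$ contains conjugation by $\mathrm{SO}(6)$. So the translates of $\pm A_{11}$ confine the eigenvalues to $[-1,1]$. The vertices of $\{a\in[-1,1]^6:\sum a_i=0\}$ are the permutations of $(1,1,1,-1,-1,-1)$. This completes the proof. \qed

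\end{document}
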